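\documentclass[10pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{itheo}{Theorem}\renewcommand{\theitheo}{\Alph{itheo}}
\newtheorem*{known}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\hh}{\widehat h}\newcommand{\im}{\operatorname{Im}}
\newcommand{\pl}{\preccurlyeq}\newcommand{\pg}{\succcurlyeq}\newcommand{\la}{\lessapprox}
\numberwithin{equation}{section}
\title{Lehmer's problem with restricted ramification\\ for abelian varieties over a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\paragraph{Abstract --}
We prove Lehmer's lower bound $c/D$ for the N\'eron--Tate height on every abelian variety over the function field of a curve in characteristic $0$, for points of degree $D$ that are unramified outside a fixed finite set. For degenerating simple abelian varieties of dimension at least $2$ we gain a power of $D$, and we only need to exclude branch points exponentially close to a bad place.

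\medskip\noindent{\it 2020 Math. Subj. Classification:} 11G10, 11G50, 14D07, 14K15, 11B30.

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$, and let $K=k(C)$ be the function field of a smooth projective curve. Let $A$ be an abelian variety over $K$, and let $\hh$ be the N\'eron--Tate height attached to a symmetric ample line bundle. Lehmer's conjecture for $A$ predicts a constant $c>0$ such that
\begin{equation}\tag{$L$}\label{L}
\hh(P)\geq \frac{c}{[K(P):K]}\qquad\text{for all }P\in A(\overline K)\text{ with }\hh(P)\neq0 .
\end{equation}
When $A$ has good reduction everywhere, \eqref{L} holds because intersection numbers are integers. A degenerate fibre introduces denominators that depend on the ramification of $K(P)$ above it. The following bounds are known in that case.

\begin{known}
Let $P$ be a non-torsion point of degree $D\geq2$.
\begin{enumerate}
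\item[(i)] {\rm(\cite{HS90,Sil24})} If $A$ is a non-isotrivial elliptic curve, then $\hh(P)\gg D^{-2}$.
\item[(ii)] {\rm(\cite{Loo24})} If $A$ is geometrically simple of dimension $g$ and does not have potentially good reduction everywhere, then $\hh(P)\gg D^{-2g-3}(\log D)^{-2g}$.
\end{enumerate}
\end{known}

Looper and Silverman \cite{LS} obtained the exponent $2$ conditionally for surfaces, and Plessis and Sahoo \cite{PS25} state a bound with exponent $2$ under a hypothesis of bad reduction. The Lang--Silverman bounds of \cite{LY26,GG26} deteriorate with the gonality or the genus of $K(P)$.

For a finite set $\Sigma$ of places, let $K_\Sigma$ be the maximal extension of $K$ unramified outside $\Sigma$. Our first result reaches the conjectured exponent over this field.

\begin{itheo}\label{A}
For every abelian variety $A$ over $K$ and every finite set $\Sigma$, there is $c>0$ such that every $P\in A(K_\Sigma)$ with $\hh(P)\ne0$ satisfies $\hh(P)\geq c/[K(P):K]$.
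\end{itheo}

There is no assumption on the dimension, the endomorphisms, the monodromy or the reduction of $A$. The set $\Sigma$ may contain the bad places, and the ramification above it is arbitrary. Division points on an elliptic curve show that the exponent is optimal.

The main step is the following stronger statement in higher dimension.

\begin{itheo}\label{B}
Let $k=\C$, and fix a Riemannian metric on $C$. Let $A$ be geometrically simple of dimension $g\geq2$, and assume that it does not have potentially good reduction everywhere. There are $c,\kappa>0$ with the following property. Let $P$ be a non-torsion point of degree $D$ such that $K(P)/K$ is unramified in the punctured discs of radius $\exp(-D^{\kappa})$ around the bad places. Then
\[\hh(P)\geq c\,D^{-1+\kappa}.\]
\end{itheo}

These results fall short of the full conjecture \eqref{L}. We need no condition on ramification for elliptic curves (Theorem~\ref{ell}), but we do not know how to remove the one in Theorem~\ref{B}. It enters only through Lemma~\ref{cusp}.

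Here is the idea for Theorem~\ref{B}. As in the proof of the geometric Bogomolov conjecture \cite{CGHX21}, we read the height as an integral of the Betti form. A counterexample gives $D$ points of a real torus that are invariant under monodromy up to about $D^{-1/2}$. Near a degenerate fibre they split into \emph{strings}, which are approximate cosets of finite cyclic groups. Conjugating the local monodromy gives several transverse families of strings. We bound the union of the strings that cross a given one, either by a parallelogram (submodularity) inequality or by counting arithmetic progressions. The resulting overlaps force the points to lie near torsion points, and this contradicts the ampleness of the Hodge bundle. The overlap count is a form of Bourgain's bush argument \cite{Bou91}, and the aim of placing an almost invariant set near torsion points follows \cite{BFLM11}.

For elliptic curves we reduce modulo $13$. We combine the Bernoulli kernel of Hindry and Silverman \cite{HS90} with a Frobenius congruence in the manner of Dobrowolski \cite{Dob79}. Supersingular places are used for height bounds over number fields in \cite{Hab13,Mel26}.

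\paragraph{Plan of the paper --}
Section~\ref{s1} contains the reductions and the facts on monodromy. Section~\ref{s2} constructs the strings, and Section~\ref{s3} shows that they stay away from torsion points. Section~\ref{s4} bounds unions of strings. We finish the proof of Theorem~\ref{B} in Section~\ref{s5}, and treat elliptic curves in Section~\ref{s6}.

\paragraph{General notation --}
We put $H(P)=[K(P):K]\,\hh(P)$. On a real torus, $|\cdot|$ is the distance to $0$, and characters take values in $\R/\Z$. If $b\in\R/\Z$ has order $o$, then for all $u$ and $\varepsilon$,
\begin{equation}\tag{$*$}\label{circ}
\text{the proportion of }t\in\Z/o\text{ with }|u+tb|\leq\varepsilon\text{ is at most }1/o+2\varepsilon .
\end{equation}

\section{Preliminaries on heights and monodromy}\label{s1}

\subsection{Reductions}
Both theorems may be proved after a finite extension of $K$, an isogeny, or a change of line bundle. We therefore assume that $A$ is semi-stable.

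\begin{lemm}\label{int}
The values of $H$ at points of bounded degree have bounded denominators. If $A$ has good reduction everywhere, all values of $H$ have bounded denominators.
\end{lemm}
\begin{proof}
A power of the line bundle has a cubical extension to the identity component of the N\'eron model, and its degree on a multisection is a fixed multiple of $H$ \cite[Chapters II and III]{MB85}. A multiple of $P$, bounded in terms of its degree, extends to such a multisection. In the case of good reduction, $P$ itself does.
\end{proof}

\begin{proof}[Proof that Theorems \ref{B} and \ref{ell} imply Theorem \ref{A}]
By the Lefschetz principle we may take $k=\C$. Projection to an isogeny factor does not enlarge $K(P)$ and multiplies heights by at most a constant. So we may assume that $A$ is geometrically simple. Lemma~\ref{int} settles the cases of good reduction and of bounded degree. In the remaining cases Theorem~\ref{ell} or Theorem~\ref{B} applies.
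\end{proof}

\subsection{Monodromy}
Until the end of Section~\ref{s5}, $A$ is as in Theorem~\ref{B}. Let $V_\Z$ be the first homology of a smooth fibre. Put $V=V_\Z\otimes\Q$ and $T=V_\R/V_\Z$, and let $\Gamma$ be the monodromy group. We may assume that $A$ is principally polarized, that its endomorphisms are defined over $K$, and that the Zariski closure $G$ of $\Gamma$ is connected. Its Lie algebra $\g$ is semisimple \cite{Del71}. Put $\nu=\dim\g$.

Fix a bad place, with local monodromy $U=1+N$. Then $N^2=0$, and the rank $r$ of $N$ satisfies $1\le r\le g$. Given $\gamma_i\in\Gamma$, write
\[N_i=\gamma_iN\gamma_i^{-1},\qquad U_i=1+N_i,\qquad W_i=N_iV,\qquad T_i=N_iT.\]
We call $\gamma_1,\dots,\gamma_\nu$ a \emph{frame} if the $N_i$ form a basis of $\g$ and $N_i:W_j\to W_i$ is bijective for all $i\ne j$.

\begin{lemm}\label{mono}
\begin{enumerate}
\item[(a)] The algebra $\g$ is $\Q$-simple and acts irreducibly on $V$.
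\item[(b)] We have $\dim\g z\geq4$ for every non-zero $z\in V$.
\item[(c)] There is an infinite sequence in $\Gamma$ of which any $\nu$ terms form a frame.
\end{enumerate}
\end{lemm}
\begin{proof}
(a) Take a Hodge generic fibre. Its endomorphism algebra $\mathfrak D$ is a division algebra, and its Mumford--Tate group contains $G$ as a normal subgroup \cite{And92}. Let $\g_1$ be a $\Q$-simple ideal in which $N$ has a non-zero component. Then $V^{\g_1}$ is a proper Hodge substructure, hence zero.

By Galois conjugation, each simple factor of $\g_{1,\R}$ contains a non-zero nilpotent element, so it is not compact. The Weil operator induces a Cartan involution. Hence the Hodge grading $\mu\in\operatorname{End}V_\C$ acts non-trivially on every simple factor of $\g_{1,\C}$. Write $\mu=\mu_1+\mu'$, where $\mu_1\in\g_{1,\C}$ and $\mu'$ commutes with $\g_1$. Since $\mu$ has only two eigenvalues, exactly one simple factor acts on each isotypic component of $V_\C$, and $\mu'$ is scalar there. Thus $\operatorname{End}_{\g_1}V$ commutes with $\mu$ and lies in $\mathfrak D$. So $V$ is irreducible. Any other simple ideal would lie in $\mathfrak D$ and commute with $\g$, which is impossible.

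(b) By (a), $z$ has a non-zero image in each irreducible quotient of $V_\C$. If $\g_\C$ has several simple factors, each contributes at least $2$ to $\dim\g z$. Suppose that $\g_\C$ is simple. It is not $\mathfrak{sl}_2$, since $N^2=0$ would then give $V=\Q^2$. In a non-trivial irreducible representation, the smallest non-zero orbit is that of a highest weight vector. Its dimension is at least $4$, except for the symmetric powers of $\C^3$ and of its dual under $\mathfrak{sl}_3$, where it is $3$. In that case $V_\C$, being self-dual, contains both kinds. Their highest weight vectors have different stabilizers, so again $\dim\g z\ge4$.

(c) The conjugates of $N$ span $\g$ by (a). By the Jacobson--Morozov theorem, $N\gamma N$ has rank $r$ for generic $\gamma\in G$. As $\Gamma$ is Zariski dense, we can choose the terms one after the other.
\end{proof}

\section{Points of small height near a degenerate fibre}\label{s2}

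Suppose that Theorem~\ref{B} is false. Letting $c$ and $\kappa$ tend to $0$ and using Lemma~\ref{int}, we obtain a sequence of non-torsion points $P$ with $D\to\infty$ and $H(P)\le D^{o(1)}$. The corresponding covers $C'\to C$ are unramified in punctured discs of radius $\exp(-D^{o(1)})$ around the bad places. All estimates below are along this sequence. We write $u\la v$ for $u\le D^{o(1)}v$, and put
\[\delta=D^{-1/2}.\]

\subsection{The energy of a point}
Uniformize the locus of good reduction by the upper half-plane, with coordinate $\tau$ and $y=\im\tau$. If a bad place is put at $i\infty$ with width $1$, the period matrix takes the form
\[\Omega(\tau)=\tau B+\Omega_0(e^{2\pi i\tau}),\qquad B=\operatorname{diag}(B_1,0).\]
Here $B_1$ is integral and positive definite, $\Omega_0$ is holomorphic at $0$, and the lower right block of $\im\Omega_0(0)$ is positive definite. The subscripts $1,2$ refer to the two blocks.

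A local lift $z=\beta'+\Omega\beta''\in\C^g$ of $P$ has Betti coordinates $\beta=(\beta',\beta'')$, and $N\beta=(B\beta'',0)$ at the chosen place. Put $v=dz/d\tau-(d\Omega/d\tau)\beta''$, so that $d\beta'+\Omega\,d\beta''=v\,d\tau$. The integral of the Betti form over $C'$ is a constant multiple of $H(P)$ (\cite[Theorem B]{GV}; see \cite{CDMZ} for $g=1$). Thus
\begin{equation}\label{energy}
\int_{C'}{}^t\bar v\,(\im\Omega)^{-1}v\;|d\tau|^2\la1 .
\end{equation}
We call this integral the energy. Near a bad place its integrand is $\gg|\nabla\beta''|^2+|v_2|^2+|v|^2/y$.

Choose $y_0$ with $10\log D\le y_0\le D^{o(1)}$, such that $C'$ is unramified over $y>y_0-1$ at every bad place, and such that the integrand of \eqref{energy} has integral $\la1$ over the lines $y=y_0$. Let $w\in C'$ lie above a bad place, with ramification index $n$. A multiple of $P$ extends at $w$ to the identity component of the N\'eron model. So on $y\ge y_0$ we have a lift
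\[z=\tau a+f(\tau),\qquad a\in\tfrac1n\Z^g,\quad a_2=0,\]
where $f$ is bounded, holomorphic and $n$-periodic. Subtracting a period, we may assume that $|\beta''|\le D$ on $y=y_0$. Let $\|\cdot\|_y$ be the $L^2$ norm on $[0,n]+iy$.

\begin{lemm}\label{cusp}
For $y\geq y_0+1$, summing over the points $w$ above a bad place, we have
\[\sum_w\|B\beta''-a\|_y^2\la y^{-2},\qquad \sum_w\int_{y_0+1}^\infty\big(\|f'\|_y^2+\|v\|_y^2\big)\,dy\la1 .\]
If $B$ has rank $g$, we also have $\sum_w\|f-f(i\infty)\|_y^2\la1$.
\end{lemm}
\begin{proof}
Put $M=|a|+\sup|\beta''|$. The maximum principle for $\im f$ gives $M\ll y_0(D+|a|)$. Let $S_{ij}$ be the blocks of $\im\Omega_0(0)$. Set
\[\Lambda=S_{12}S_{22}^{-1},\quad S_0=(S_{11}-\Lambda S_{21})B_1^{-1},\quad F=f_1-\Lambda f_2,\quad p=B_1\beta_1''-a_1 .\]
From $\im z=(\im\Omega)\beta''$ we get
\[\im F-S_0a_1=(y+S_0)\,p+O(Me^{-2\pi y}).\]
The left side is bounded, harmonic and periodic, so its norm does not increase with $y$. Therefore
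\[\|p\|_y\le 2(y_0/y)\|p\|_{y_0}+O(MD^{-50}/y).\]
If $\epsilon_w$ is the energy of the disc around $w$, integration of $\partial p/\partial y$ gives $\|p\|_{y_0}\le\|p\|_{4y_0}+O(\sqrt{y_0\epsilon_w})$. Taking $y=4y_0$ above, we obtain $\|p\|_{y_0}\ll\sqrt{y_0\epsilon_w}+MD^{-50}$. This implies $|a|\ll D$, so all terms involving $M$ are negligible. The first estimate follows.

Expanding $F$ in a Fourier series now gives $\sum_w\|F-F(i\infty)\|_{y_0}^2\la1$, and then $\sum_w\int_{y_0+1}^\infty\|F'\|_y^2\,dy\la1$. Finally $v=f'-(p,0)+O(Me^{-2\pi y})$, and \eqref{energy} controls $v_2$, hence $f_2'$.
\end{proof}

\subsection{Strings}
Put the chosen bad place at $i\infty$, and fix a closed disc $\mathbb D$ in the half-plane. The Betti coordinates of $P$ above $\tau$ form a multiset $Z_\tau$ of $D$ points of $T$. Let $\operatorname{dist}(Z,Z')^2$ be the least sum of squared distances over all bijections between two such multisets.

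\begin{prop}\label{strings}
There is $\tau_0$ such that $Z_{\tau_0}=(x(s))_{s\in S}$ has the following properties.
\begin{enumerate}
\item[(a)] The mean of $\operatorname{dist}(Z_{\tau_0},Z_\tau)^2$ over $\tau\in\mathbb D$ is $\la1$.
\item[(b)] For each fixed $\gamma\in\Gamma$, there is a permutation $\pi_\gamma$ of $S$ with $\sum_s|x(\pi_\gamma s)-\gamma x(s)|^2\la1$.
\item[(c)] There are a partition of $S$ into \emph{strings} and a map $x^*:S\to T$. Each string has a \emph{label} $a\in NT$ of finite order $e$, and $x^*$ maps it bijectively onto a coset of $\langle a\rangle$. Moreover
\[\sum_s|Nx(s)-a(s)|^2\la1,\qquad\sum_s\frac{|x(s)-x^*(s)|^2}{e(s)}\la1 .\]
If $r=g$, the denominator $e(s)$ can be omitted.
\end{enumerate}
\end{prop}
\begin{proof}
We prove the estimates on average over $\tau_0\in[0,1]+i[y_0+1,y_0+2]$. Markov's inequality, with summable weights on the countably many $\gamma$, then gives a suitable $\tau_0$.

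Let $\gamma$ be a deck transformation. The convex hull of this square and of $\gamma\mathbb D$ has diameter $D^{o(1)}$, and the integral of $\sum|\nabla\beta|^2$ over it is $\la1$. Following the sheets along segments and applying Cauchy--Schwarz, we get (a) for every $\gamma\mathbb D$ in place of $\mathbb D$. Since $Z_{\gamma\tau}=\gamma Z_\tau$, the triangle inequality gives (b).

The points of $Z_{\tau_0}$ that belong to $w$ are the $z(\tau_0+j)$, for $j\in\Z/n$. The order $e$ of $a$ in $T$ divides $n$. Cut $\Z/n$ into intervals of length $e$, and define $x^*$ by replacing $f$ by its mean on each interval. Fourier expansion gives $\|f(\cdot+j)-f\|_y^2\ll j\int_y^\infty\|f'\|_u^2\,du$. We use this for $j<e$, and (c) follows from Lemma~\ref{cusp}.
\end{proof}

We call the elements of $S$ \emph{sheets}. Given a frame, we transport (c) by $\pi_{\gamma_i}$ and $\gamma_i$. This gives a partition of $S$ into \emph{$i$-strings}, with labels $a_i\in T_i$ of order $e_i$ and a map $x_i^*$. They satisfy (c) with $N_i$ in place of $N$.

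\section{Repulsion from torsion points}\label{s3}

\subsection{Separated invariant sets}

\begin{prop}\label{repel}
There is $\kappa_0>0$, depending only on $A$, with the following property. Fix $0<\alpha\le1/2$. Let $\Theta\subset T$ be a $\Gamma$-stable set of torsion points whose mutual distances are at least $\delta D^\alpha$. Then, for large $D$, at most $D^{1-\kappa_0\alpha}$ sheets lie within $\delta D^{\alpha/8}$ of $\Theta$.
\end{prop}
\begin{proof}
By Lemma~\ref{mono}(a), $N$ acts non-trivially on every constituent of $V_\C$, so none is unitary. By Fujita's theorem, the Hodge bundle is the sum of an ample bundle and a unitary sub-local system (see \cite{CD17}). It is therefore ample. So the Lie algebra of the N\'eron model has a Finsler norm, smooth outside $0$, such that $dd^c\log|z|$ dominates a fixed positive form on $C$ for every local holomorphic section $z$.

The set $\Theta$ defines a torsion multisection. On a fundamental domain, the Betti coordinates of a vector $z$ are $O(|z|)$. Hence at each point of $C'$ with good reduction there is at most one $z$, of norm less than a small multiple of $\delta D^\alpha$, with $P-\exp z\in\Theta$. Where it exists, $z$ is holomorphic. Its zeros are isolated, because $P$ is not torsion.

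Put $y_2=D^{\alpha/4}$ and
\[\ell=\log|z|+\epsilon\chi\log(1/y+1/y_2),\]
where $\chi$ is a fixed cutoff equal to $1$ near the bad places and $\epsilon>0$ is a small constant. Then $dd^c\ell\geq0$. Outside the regions $y>y_2$, whose preimage in $C'$ has hyperbolic area $O(D/y_2)$, it dominates a fixed multiple of the hyperbolic area form. Also $|d\ell|$ is bounded by a multiple of the hyperbolic line element plus $|v\,d\tau|/|z|$. By \eqref{energy} and Lemma~\ref{cusp}, we have $\int_{C'}|v\,d\tau|^2\la1$.

Let $\mathcal A(t)$ be the hyperbolic area of $\{\ell\le t\}$ divided by $D$, for $\delta D^{\alpha/4}\le e^t\le\delta D^{\alpha/2}$. Take a smooth non-decreasing function $\varphi$ with $\varphi(u)=u$ for $u\le0$, and constant for $u\ge1$. Extend $\varphi(\ell-t)$ by this constant where $z$ is undefined. This function is bounded above, so its $dd^c$ has total mass at most $0$ on the punctured curve. Since $dd^c\varphi(\ell-t)=\varphi'\,dd^c\ell+\varphi''\,d\ell\wedge d^c\ell$, we obtain
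\[\mathcal A(t)\ll\mathcal A(t+1)-\mathcal A(t)+D^{-\alpha/4}.\]
Iterating about $(\alpha/4)\log D$ times gives $\mathcal A(\log(\delta D^{\alpha/4}))\ll D^{-2\kappa_0\alpha}$, for some $\kappa_0\in(0,1/10)$ depending only on $A$.

By Proposition~\ref{strings}(a), on average over $\tau\in\mathbb D$, only $D^{1-\alpha/4+o(1)}$ sheets move by more than $\delta D^{\alpha/8}$ between $\tau_0$ and $\tau$. The proposition follows.
\end{proof}

\begin{coro}\label{popular}
Assume that $r=g$. There is $\kappa_1>0$, depending only on $A$, such that the following holds for each fixed frame and large $D$. A non-zero character $\xi$ of $T_j$ with $|\xi|\le D^{2/5}$ kills $a_j(s)$ for at most $D^{1-\kappa_1}$ sheets $s$.
\end{coro}
\begin{proof}
Suppose not, and put $\chi=\xi\circ N_j$ and $\lambda=\delta D^{2\kappa_1}$. Discard the sheets where one of the errors in Proposition~\ref{strings}(c) exceeds $\lambda$. On a set of density at least $D^{-\kappa_1}/2$ we then have $|\chi(x(s))|\ll|\chi|\lambda$.

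Suppose that a character $\chi'$ satisfies such a bound on a set of density $\rho$, with $|\chi'|\lambda=o(\rho)$. Apply \eqref{circ} to the $i$-strings in which this set has density at least $\rho/2$. We find $o\le4/\rho$ and a subset of density at least $\rho^2/8$ on which $o\chi'(a_i)=0$. On that subset, $o\chi'\circ N_i$ satisfies a bound of the same form.

Since $V$ is irreducible, the algebra $\Q[\Gamma]$ is simple. It is spanned by the non-empty words of length at most $4g^2$ in the $N_i$. After a number of steps bounded in terms of $g$, we get an integer $n\le D^{O(\kappa_1)}$ and a set of density $D^{-O(\kappa_1)}$ on which all the $a_i$ lie in
\[\Theta_0=\{\theta\in T:\ n\chi(u\theta)=0\text{ for all }u\in\Z[\Gamma]\}.\]
This group is $\Gamma$-stable, and by irreducibility its non-zero elements have norm $\gg1/(n|\chi|)$. Choose an integer $n_0>0$ in $\sum\Z[\Gamma]N_i$. Our sheets lie within $O(\lambda)$ of $n_0^{-1}\Theta_0$. For small $\kappa_1$ this contradicts Proposition~\ref{repel} with $\alpha=1/20$.
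\end{proof}

\subsection{Orbits of torsion points}
Put $\g_\Z=\g\cap\operatorname{End}V_\Z$. For a torsion point $\theta\in T$, let $\Phi(\theta)$ be the order of the group $\g_\Z\theta$. The function $\Phi$ is $\Gamma$-invariant.

\begin{lemm}\label{orbit}
\begin{enumerate}
\item[(a)] Distinct torsion points satisfy $|\theta-\theta'|\gg(\Phi(\theta)\Phi(\theta'))^{-1/4}$.
\item[(b)] Fix a frame. Let $\theta$ have order $n$, and let $\mathcal T\subset(\Z/n)^\nu$ have density $\rho$. The number of distinct points $U_\nu^{t_\nu}\cdots U_1^{t_1}\theta$ with $t\in\mathcal T$ is $\gg_\varepsilon n^{-\varepsilon}\rho^{4g+1}\Phi(\theta)$.
\end{enumerate}
\end{lemm}
\begin{proof}
(a) Let $z\in V$ be a shortest lift of $\theta-\theta'$. By Lemma~\ref{mono}(b), four elements of a fixed basis of $\g_\Z$ map $z$ to independent vectors. Their combinations with coefficients less than a small multiple of $1/|z|$ are distinct in $T$. Hence $|z|^{-4}\ll\Phi(\theta-\theta')\le\Phi(\theta)\Phi(\theta')$.

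(b) For each prime $p\mid n$, lift the $p$-part of $\theta$ to $z\in V_{\Q_p}$. Let $\Phi_p$ be the index of $V_{\Z_p}$ in $V_{\Z_p}+\sum\Z_pN_iz$, so that $\prod\Phi_p\gg\Phi(\theta)$. A basis of the larger lattice can be extracted from these generators. So some minor $J_p(t)$ of the Jacobian of $t\mapsto(1+t_\nu N_\nu)\cdots(1+t_1N_1)z$ satisfies $|J_p(0)|_p=\Phi_p$.

By change of variables and B\'ezout's theorem, $|J_p|_p$ has integral $O(1)$ over the preimage in $\Z_p^\nu$ of any coset of $V_{\Z_p}$. Moreover $J_p$ has degree at most $2g$ in each variable. Factoring it in one variable at a time gives $\int|J_p|_p^{-1/4g}\ll\Phi_p^{-1/4g}$, uniformly in $p$. Put $J=\prod|J_p|_p$ on $\prod\Z_p^\nu$, and let $M$ be the number to be estimated. H\"older's inequality gives
\[\rho^{4g+1}\le\Big(\int_{\mathcal T}J\Big)\Big(\int J^{-1/4g}\Big)^{4g}\le M\prod_{p\mid n}\frac{O(1)}{\Phi_p}.\qedhere\]
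\end{proof}

\section{A parallelogram inequality and unions of strings}\label{s4}

\subsection{Uniform families of strings}
From now on, $c$ denotes a positive constant that depends only on $A$ and may change from line to line. Fix $\eta>0$, small in terms of the finitely many such constants below. Write $u\pl v$ if $u\le D^{O(\eta)}v$ for large $D$, where the constant in the exponent depends only on $A$. Write $u\approx v$ if $u\pl v\pl u$. Logarithms, divisor functions and constants depending on the frame are $\pl1$.

A set of sheets is \emph{large} if its density is bounded below along a subsequence, to which we then pass. To \emph{shrink} it is to replace it by a large subset. Given finitely many partitions of $S$, we can shrink a large set so that its density in each part that it meets is bounded below: it suffices to delete the poor parts one at a time. We call this \emph{pruning}.

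Choose $m$ such that $m\le e(s)\le mD^\eta$ on a large set $E_0$, and put
\[\Delta=\delta\quad\text{if }r=g,\qquad\Delta=\delta\sqrt m\quad\text{if }r<g.\]
Divide each torus that occurs into cubes of side comparable to $\Delta$, called \emph{cells}. Shrink $E_0$ so that, for numbers $q,\lambda_1,\dots,\lambda_r$ independent of $s$, the group $\langle a(s)\rangle$ meets $\approx q$ cells, and the lattice $a(s)^\perp$ of characters of $NT$ killing $a(s)$ has successive minima $\approx\lambda_1\le\dots\le\lambda_r$.

By Lemma~\ref{mono}(c) and the pigeonhole principle, there is a frame for which $E=\bigcap_i\pi_{\gamma_i}E_0$ is large. We fix it. After shrinking $E$, all $s\in E$ and all $i$ satisfy
\begin{equation}\label{err}
|N_ix(s)-a_i(s)|\pl\delta,\qquad|x(s)-x_i^*(s)|\pl\Delta .
\end{equation}
A finite group is either $\Delta$-separated or contains the multiples of a non-zero element of norm less than $\Delta$. Thus
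\begin{equation}\label{q}
\min(m,1/\Delta)\pl q\pl m .
\end{equation}

\begin{lemm}\label{long}
If $r<g$, then $X=D/m$ is at least $D^c$.
\end{lemm}
\begin{proof}
Each $a_i$ takes at most $X$ values on $E$, and $(N_i):T\to\prod T_i$ has finite kernel. So $x(E)$ lies in $O(X^\nu)$ balls of radius $\pl\delta$. Put $J=X^\nu D^\eta$. By Poincar\'e recurrence, all but $o(D)$ sheets of $E$ return to their own ball after some number $j_i\le J$ of iterations of $\pi_{U_i}$. By Proposition~\ref{strings}(b), all but $o(D)$ of these satisfy $|j_iN_ix(s)|\pl J^3\delta$ for every $i$. They lie at distance $\pl J^{\nu+3}\delta$ from the torsion points of order $O(J^\nu)$. If $X<D^c$ with $c$ small, this contradicts Proposition~\ref{repel} for $\alpha=1/4$ and the set of points of order at most $D^{1/8}$.
\end{proof}

\subsection{The parallelogram inequality}
For a subspace $Y\subset V$, let $T_Y$ be the corresponding subtorus and put $d_Y=\dim Y/2g$. Let $n_Y(s)$ be the number of sheets in the same cell of $T/T_Y$ as $s$. ``Almost all'' means all but $o(D)$.

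\begin{lemm}\label{par}
For fixed $Y,Y'$ and almost all $s$,
\begin{align}
n_Y(s)\,n_{Y'}(s)&\la n_{Y+Y'}(s)\,n_{Y\cap Y'}(s),\label{p1}\\
n_Y(s)&\pl n_0(s)^{1-d_Y}D^{d_Y}.\label{p2}
\end{align}
\end{lemm}
\begin{proof}
Suppose that, after $o(D)$ sheets are removed, each part of either of two partitions meets $D^{o(1)}$ parts of the other. Then for almost all $s$, the two parts containing $s$ have the same size up to a factor $D^{o(1)}$. We may therefore assume that the partitions for $Y$ and $Y'$ refine the one for $Y+Y'$, and that their common refinement is the one for $Y\cap Y'$. In that case $\sum_sn_Yn_{Y'}/(n_{Y+Y'}n_{Y\cap Y'})\le D$, which gives \eqref{p1}.

For \eqref{p2} we use a Harder--Narasimhan argument. Write $n_Y=n_0^{1-d_Y}D^{d_Y+f_Y(s)}$, and let $F(Y)$ be the infimum of the $u$ such that $f_Y(s)\le u$ for almost all $s$. Note that $F(0)=F(V)=0$. Let $M$ be the supremum of $F(Y)/(d_Y(1-d_Y))$ over $0\ne Y\ne V$, and suppose that $M>0$.

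Choose $Y$ and $u<F(Y)$ with $u$ very close to $Md_Y(1-d_Y)$. By Proposition~\ref{strings}(b), $f_{\gamma Y}(\pi_\gamma s)=f_Y(s)+o(1)$ for almost all $s$. The orbit $\Gamma Y$ is infinite. Hence two distinct translates $Y',Y''$ satisfy $f_{Y'},f_{Y''}\ge u-o(1)$ on a common large set. The normalized dimensions of their sum and intersection are $d_Y\pm t$, with $t\ge1/2g$. By \eqref{p1},
\[2u\le F(Y'+Y'')+F(Y'\cap Y'')\le2M\big(d_Y(1-d_Y)-t^2\big),\]
a contradiction.
\end{proof}

\subsection{Strings that cross a given string}

\begin{prop}\label{bush}
Put $Q=(Dq/m)^{r/g}/q$ if $r<g$, and $Q=D^{1-c}/m$, with $c$ small, if $r=g$. We can shrink $E$ so that the following holds for all $i\ne j$. For each $j$-string $\sigma$ there is a set of $\pl Q$ cells of $T_j$ such that, for every $s\in\sigma\cap E$, the group $N_j\langle a_i(s)\rangle$ meets $\pg q$ of them. In particular $q\pl Q$.
\end{prop}
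\begin{proof}
We treat one pair $(i,j)$ at a time. If $s,s'\in E$ lie in one $i$-string, then $a_j(s')-a_j(s)$ is at distance $\pl\Delta$ from $N_j(x_i^*(s')-x_i^*(s))$. A cell contains a proportion $\pl1/q$ of $N_j\langle a_i(s)\rangle$. So it suffices to find, for each $\sigma$, a set of $\pl Q$ cells which contains $a_j(s')$ for a positive proportion of the $i$-string of each $s\in\sigma\cap E$, with $s'$ satisfying \eqref{err}.

\emph{The case $r<g$.} Let $Y=W_i+W_j$, so that $d_Y=r/g$. Shrink $E$ so that \eqref{p2} holds on $E$ and $n_0(s)\approx\mu$, with $\mu$ independent of $s$. Prune it with respect to the strings and the cells of $T$. At most $D/m$ $j$-strings meet $E$, and each does so in $\pl q$ cells. Hence $\mu\pg m/q$.

Consider the sheets of $E$ at distance $\pl\Delta$ from the coset of $T_Y$ that contains $x_j^*(\sigma)$. By \eqref{p2} and pruning, they occupy $\pl(D/\mu)^{r/g}\pl qQ$ cells of $T$. They include all $s'\in E$ in an $i$-string through $\sigma\cap E$, and all sheets of $E$ in the $j$-string of such an $s'$. Each of these $j$-strings occupies $\pg q$ cells. Two of them share no cell unless their labels are at distance $\pl\Delta$. So the labels $a_j(s')$ lie in $\pl Q$ cells.

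\emph{The case $r=g$.} If $m<D^{1/4}$, the groups in the statement have $\pl m^2\le Q$ elements in all. Assume that $m\ge D^{1/4}$. Let $\mathcal B$ be the set of centres of the cells that meet $a_j(E)$, so that $|\mathcal B|\le D/m$.

By Varnavides' theorem \cite{Var59}, a subset of $\Z/e$ with density bounded below contains $\gg e^2$ progressions of length three. So there is a large set $E'\subset E$ whose elements $s$ each begin $\gg m$ progressions $(s,s',s'')$ lying in $E$ and in their $i$-string. For a $j$-string $\sigma$, count the cells containing the labels $a_j(s')$ obtained from $s\in\sigma\cap E'$. If the count is at most $Q$ for the strings through a large subset of $E'$, we are done.

Otherwise, for a large set of $s$, there are more than $Q$ pairs $(u',u'')\in\mathcal B^2$ with $|N_jx_i^*(s)-2u'+u''|\le\lambda$, where $\lambda\approx\delta$. Majorize this condition by a Fej\'er kernel and sum over all of $S$. Let $\phi(\xi)$ be the proportion of sheets with $\xi(N_ja_i(s))=0$, and put $\widehat{\mathcal B}(\xi)=\sum_{u\in\mathcal B}e^{2\pi i\xi(u)}$. We get
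\[Q\ll\lambda^r\sum_{|\xi|\le1/\lambda}\phi(\xi)\,|\widehat{\mathcal B}(\xi)\widehat{\mathcal B}(2\xi)|.\]
By Parseval's identity, the terms with $\phi(\xi)\le D^{-2c}$ contribute $\pl D^{1-2c}/m$, which is negligible. So there are $\gg\lambda^{-r}mD^{-1-c}$ characters with $\phi(\xi)>D^{-2c}$. As $r\ge2$, some cube of side $D^{3/8+2c}$ contains $2D^{2c}$ of them. Two of these vanish together for a proportion $\gg D^{-4c}$ of the sheets. Their difference, composed with $N_j$, contradicts Corollary~\ref{popular} when $c$ is small.
\end{proof}

\begin{coro}\label{num}
The number $\psi=\max(1/m,q/Q)$ satisfies $D^cq^{1/r}\Delta\le\psi\pl1$. If $r=g$, then $m\le D^{1/2-c}$.
\end{coro}
\begin{proof}
Let $r=g$. Then $q\pl Q$ and \eqref{q} give $m\le D^{1/2-c}$ and $q\approx m$. Hence $\psi\pg Q^{-1/2}\ge D^cm^{1/2}\delta$, which suffices since $r\geq2$.

Let $r<g$. Then $\Delta=X^{-1/2}$ and $Q\le(Xq)^{r/(r+1)}/q$. Write $q=X^u$, and put $u_0=r/(2r+2)$ and $\epsilon=r/(4(r+1)^2)$. If $u\le u_0-\epsilon$, then $q\approx m$ by \eqref{q}, and $1/m\pg X^\epsilon q^{1/r}\Delta$. Otherwise, the ratio of $q/Q$ to $q^{1/r}\Delta$ is at least $X$ to the power
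\[u\,\frac{r^2+r-1}{r^2+r}-\frac{r-1}{2r+2}.\]
This exponent equals $2\epsilon$ at $u_0$ and has slope in $(0,1)$, so it is at least $\epsilon$. We conclude by Lemma~\ref{long}.
\end{proof}

\section{End of the proof of Theorem \ref{B}}\label{s5}

\subsection{Short characters}
We use the following consequence of Minkowski's second theorem. If a lattice has successive minima $\mu_l$ for some norm, then the number of its points of norm at most $L$ is comparable to $\prod\max(1,L/\mu_l)$. In particular, if these points span a space of dimension $d'$, then multiplying $L$ by $R\geq1$ multiplies their number by $\gg R^{d'}$.

By transference, $\langle a\rangle$ has covering radius $\pl1/\lambda_1$, so $q\pg\min(\lambda_1,1/\Delta)^r$. Corollary~\ref{num} then gives $\lambda_1\pl q^{1/r}$. Put $R=D^{\sqrt\eta}$, and choose $L$ between $q^{1/r}R^2$ and $q^{1/r}R^{3r+2}$ such that no $\lambda_l$ lies in $[L/R,LR]$. We still have
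\begin{equation}\label{psi}
\psi\ge D^cL\Delta .
\end{equation}
Let $d\ge1$ be the number of $\lambda_l$ less than $L$, and put $n=\prod_{l\le d}L/\lambda_l$. For $s\in E$, let $\Xi_i(s)$ be the set of characters $\xi$ of $T_i$ with $|\xi|\le L$ and $\xi(a_i(s))=0$. It has $\approx n$ elements and spans a space $F_i(s)$ of dimension $d$. Every subset with $\pg n$ elements spans $F_i(s)$.

\begin{lemm}\label{order}
We can shrink $E$ so that, for all $i\ne j$ and $s\in E$, there is an integer $o\pl1/\psi$ such that $\xi(N_ia_j(s))$ has order exactly $o$ for $\pg n$ characters $\xi\in\Xi_i(s)$.
\end{lemm}
\begin{proof}
Fix $(i,j)$, prune $E$, and let $\sigma$ be a $j$-string meeting $E$. Call $\xi$ \emph{rare} if it belongs to $\Xi_i(s)$ for fewer than $D^{-C_1\eta}\psi|\sigma|$ sheets $s\in\sigma\cap E$, where $C_1$ is a large constant. Along $\sigma$, the point $N_ix_j^*$ moves by multiples of $N_ia_j$. So by \eqref{err}, \eqref{circ} and \eqref{psi}, $\xi(N_ia_j)$ has order $\pl1/\psi$ whenever $\xi$ is not rare.

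Let $\sigma^*$ be the set of $s\in\sigma\cap E$ for which more than half of $\Xi_i(s)$ is rare. By the divisor bound, it suffices to show that $\sigma^*$ is less than half of $\sigma\cap E$. Suppose not. We will find $\sigma'\subset\sigma^*$, of size $\rho|\sigma|>0$, such that
\begin{equation}\label{union}
\Big|\bigcup_{s\in\sigma'}\Xi_i(s)\Big|\pl n\rho/\psi .
\end{equation}
Counting the pairs $(s,\xi)$ with $s\in\sigma'$ and $\xi\in\Xi_i(s)$ rare then gives a contradiction for large $C_1$.

If $\psi=1/m$, take $\sigma'=\sigma^*$ and use $L^r\pl nm$.

Let $\psi=q/Q$, and let $\mathcal C_s$ be the set of cells from Proposition~\ref{bush} that meet $N_j\langle a_i(s)\rangle$. By Cauchy--Schwarz, the mean of $|\mathcal C_s\cap\mathcal C_{s'}|$ over $\sigma^*\times\sigma^*$ is $\pg q\psi$. So there are $s'$, a number $u$, and a set $\sigma'$ with $\rho u\pg\psi$, such that $|\mathcal C_s\cap\mathcal C_{s'}|\ge uq$ for all $s\in\sigma'$. For such an $s$, a proportion $\pg u$ of $N_j\langle a_i(s')\rangle$ lies within $O(\Delta)$ of $N_j\langle a_i(s)\rangle$.

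The map $N_j:T_i\to T_j$ is a fixed isogeny. Hence a fixed multiple of any $\xi\in\Xi_i(s)$ is $O(L\Delta)$ on a proportion $\pg u$ of $\langle a_i(s')\rangle$. Since $u\pg\psi$, \eqref{circ} and \eqref{psi} show that $\xi(a_i(s'))$ has order $\pl1/u$. This leaves $\pl1/u$ possible values, by the divisor bound. Each is taken by $\pl n$ characters of norm at most $L$. This proves \eqref{union}.
\end{proof}

\subsection{Exact relations between labels}
Say that two sheets of $E$ are in the same \emph{$j$-class} if they lie in one $j$-string and have the same integers $o$ for all $i\ne j$. These integers divide $e_j$, so each string has $\pl1$ classes. After deleting $o(D)$ sheets, every non-empty class has $\pg m$ elements. We do this again whenever we shrink $E$. Number each $j$-string as $(s_t)$, with $x_j^*(s_t)=x_j^*(s_0)+ta_j$.

\begin{prop}\label{exact}
We have $m\le D^{1/2-c}$. If $s_t$ and $s_{t'}$ are in the same $j$-class, then
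\[a_i(s_t)-a_i(s_{t'})=(t-t')N_ia_j\qquad\text{for all }i.\]
\end{prop}
\begin{proof}
The identity is trivial for $i=j$. Fix $i\ne j$ and a $j$-class, and put $b=N_ia_j$ and $x_0=N_ix_j^*(s_0)$. On this class, write
\[a_i(s_t)=x_0+tb+\varepsilon_t,\qquad\varepsilon_t\in W_{i,\R},\quad|\varepsilon_t|\pl\Delta .\]
Let $\Xi$ be the union, over the class, of the sets of characters given by Lemma~\ref{order}. By \eqref{circ}, each of them occurs for $\pl m/o$ sheets. Thus $|\Xi|\pg on$.

The set $\Xi$ lies in the lattice $\Lambda=\{\xi:o\,\xi(b)=0\}$. Composition with $N_i$ identifies $b^\perp$ with a sublattice of bounded index in $a_j^\perp$. So $\Lambda$ has $\pl oR^dn$ points of norm at most $RL$. It follows that its points of norm at most $L$ span a space of dimension at most $d$. This space contains $F_i(s)$, for every $s$ in the class, and also $d$ independent short vectors of $b^\perp$. Therefore
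\[F_i(s)\circ N_i|_{W_j}=F_j(s).\]
This holds for all $i\ne j$ at each $s\in E$. Let $W_i'\subsetneq W_i$ be the annihilator of $F_i(s)$. Then $N_iW_j'=W_i'$ for $i\neq j$, so $V'=\sum W_i'$ is $\g$-stable. It is not $V$, because $N_1V'=W_1'$. Hence $V'=0$ and $d=r$.

In particular $m\pl L^r\le qR^{O(1)}$. If $r<g$, then $q\pl Q$ gives $q^2\pl D^{r/g}$, so $m\le D^{1/2-c}$. For $r=g$ this is in Corollary~\ref{num}.

Now consider the lattice
\[\Lambda'=\{(\xi,u)\in\Lambda\times\R:\ u+o\,\xi(x_0)\equiv0\bmod\Z\}.\]
If $\xi\in\Xi$ comes from $s_t$, then $(\xi,o\,\xi(\varepsilon_t))$ belongs to $\Lambda'$. By \eqref{psi}, these $\pg on$ points lie in the box $|\xi|\le L$, $|u|\le D^{-c}$. The points of $\Lambda'$ in the $R$-fold dilate of this box project injectively to $\Lambda$, so they number $\pl oR^rn$. Hence the points in the box span a space of dimension at most $r$. This space contains the graph of $\xi\mapsto o\,\xi(\varepsilon_t)$ for every $t$ in the class. All the $\varepsilon_t$ are therefore equal.
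\end{proof}

\begin{coro}\label{theta}
After shrinking $E$, there are torsion points $\theta(s)$, for $s\in E$, of order $\pl m$ and with $|x(s)-\theta(s)|\pl\delta$. They satisfy $N_i\theta(s)=a_i(s)$ for all $i$, and $\theta(s_t)=U_j^{t-t'}\theta(s_{t'})$ within each $j$-class.
\end{coro}
\begin{proof}
In a $j$-class, let $e$ be the order of $b=N_ia_j$. It divides $e_j$ with bounded quotient. Put $u(s)=e/\gcd(e,e_i(s))$. If $u(s_t)=u(s_{t'})=u$, then $e/u$ kills $(t-t')b$ by Proposition~\ref{exact}, so $u$ divides $t-t'$. Thus we can shrink $E$ so that $u(s)\pl1$ for all $i,j$. The point $(a_i(s))_i$ then has order $\pl m$.

This point is at distance $\pl\delta$ from the image of $(N_i):T\to\prod T_i$. The image is a fixed subtorus and $m\delta\le D^{-c}$, so the point lies on it. Let $\theta(s)$ be its preimage nearest to $x(s)$. By Proposition~\ref{exact}, $\theta(s_t)-U_j^{t-t'}\theta(s_{t'})$ lies in the finite kernel of $(N_i)$. It has norm $\pl\Delta\leq D^{-c}$, so it is zero.
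\end{proof}

\subsection{Proof of Theorem \ref{B}}
Fix $s\in E$ and put $\theta=\theta(s)$. Starting from $s$, move successively within a $1$-class, a $2$-class, and so on. By Corollary~\ref{theta}, the point $U_\nu^{t_\nu}\cdots U_1^{t_1}\theta$ belongs to $\theta(E)$ for a proportion $\pg1$ of the tuples $t$. By Lemma~\ref{orbit}(b), there are thus $\pg\Phi(\theta)$ sheets at distance $\pl\delta$ from $\Gamma\theta$.

The points of $\Gamma\theta$ have mutual distances $\pg1/m\ge\delta D^c$. Proposition~\ref{repel} therefore gives $\Phi(\theta)\le D^{1-c}$. So $\theta(E)$ lies in the $\Gamma$-stable set of all torsion points with $\Phi\le D^{1-c}$. By Lemma~\ref{orbit}(a), the mutual distances in this set are $\gg\delta D^{c/2}$. A second application of Proposition~\ref{repel} shows that $E$ is not large, a contradiction. \hfill$\Box$

\section{Elliptic curves}\label{s6}

\begin{theo}\label{ell}
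Inequality \eqref{L} holds for every non-isotrivial elliptic curve over $K$.
\end{theo}

After adding a level $3$ structure, it suffices to treat the Hesse curve $E$ over the function field of $X=X(3)\simeq\mathbb P^1$. Its minimal model is a rational surface, defined over $\Z[1/3,\zeta_3]$, with four fibres of type $I_3$ and an action of $\mathrm{SL}_2(\mathbb F_3)$. We also use it over $\overline{\mathbb F}_p$, for $p=13$. The height $\hh$ is the one attached to the origin $O$. We view divisors on $E$ as multisets of geometric points, and put $H(Z)=\sum_{P\in Z}\hh(P)$.

\subsection{A height bound in characteristic 13}
At a cusp $v$, Tate's uniformization gives $y_v(P)=v(u(P))/v(q)\in\R/\Z$. Let $\mathbf B_2$ be the periodic second Bernoulli polynomial, and put
\[\langle Z,Z'\rangle=\frac32\sum_v\sum_{P\in Z,\,P'\in Z'}\mathbf B_2\big(y_v(P)-y_v(P')\big).\]
This form is positive semi-definite; write $\|\cdot\|$ for its seminorm. It depends only on the measures $\mu_{Z,v}=\sum_P\delta_{y_v(P)}$, so we may pair divisors of different characteristics.

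Blow up nodes of the singular fibres until the closures of $Z$ and $Z'$ avoid all nodes. On the resulting surface,
\begin{equation}\label{shioda}
Z\cdot Z'=\sum_{P,P'}\hh(P-P')-\langle Z,Z'\rangle .
\end{equation}
Indeed, after a sufficiently ramified base change and normalization, the complement of the nodes is open in the N\'eron model and the divisors are sums of sections. For sections, \eqref{shioda} is Shioda's height formula \cite{Shi90}. For effective divisors, the sum is at most $2H(Z)\deg Z'+2H(Z')\deg Z$.

The canonical class plus the reduced singular fibres is equivalent to three fibres, and blowing up nodes preserves this. A closed point $Y$ of $E$ meets all four singular fibres, so adjunction gives $Y^2\ge-3\deg Y$. Hence
\begin{equation}\label{self}
\|Y\|^2\le(3+4H(Y))\deg Y .
\end{equation}

\begin{lemm}\label{13}
There is $c_0>0$ such that, over $\overline{\mathbb F}_{13}$, every closed point $Y$ of $E$ with $H(Y)\le c_0$ is torsion.
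\end{lemm}
\begin{proof}
Take a non-torsion $Y$ with $H=H(Y)\le c_0$ and of least degree $D$. Write $[p]_*Y=lY'$, where $Y'$ is a closed point. We claim that $l\le p$. A fibre of $[p]$ has $p$ geometric points, each of multiplicity $p$, on which Galois acts through the affine group of $\mathbb F_p$. If the action has a fixed point, minimality gives $l\le p$. Otherwise it is transitive, and $l\in\{p,p^2\}$. The value $p^2$ would give $H(Y')=H(Y)$, against minimality.

Let $Y''$ be the conjugate of $Y$ by the $p^2$-Frobenius of the constant field. The points of $Y'$ and $Y''$ have different heights, so $Y'\ne Y''$. There are $p-1$ supersingular fibres. As $p\equiv1\bmod3$, each is defined over $\mathbb F_{p^2}$ with Frobenius endomorphism $[p]$. So $Y''$ and $lY'$ cut out the same cycle on each of them, and $Y'\cdot Y''\ge(p-1)D/l$. By \eqref{shioda} and \eqref{self},
\[12D/l\le(3+O(H))D/\sqrt l+O(HD).\]
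Since $3\sqrt{13}<12$, this is impossible for small $c_0$.
\end{proof}

\subsection{Specialization}
The identity at the end of the next proof is of the type used by Franel for Farey fractions.

\begin{lemm}\label{convex}
Let $\mu,\bar\mu$ be sums of $n$ Dirac masses on $\R/\Z$. Let $g\ge0$ be a continuous piecewise affine function, with slopes in $3\Z$, such that $g''=3(\mu-\bar\mu)$. Put $\mathcal E(\mu)=\frac32\iint\mathbf B_2(y-y')\,d\mu\,d\mu$. Then
\[\big|\mathcal E(\mu)^{1/2}-\mathcal E(\bar\mu)^{1/2}\big|^2\le2n\int_0^1g .\]
\end{lemm}
\begin{proof}
Let $\varphi$ be convex on $\R$, with slopes in $3\Z$ and $\varphi''=3\mu$. By Legendre duality, write
\[\varphi=\max_i(3iy-\alpha_i),\qquad\varphi-g=\max_i(3iy-\alpha_i-b_i),\]
where $b_i\ge0$ is $n$-periodic. The atoms of $\mu$ and $\bar\mu$ are $y_i=(\alpha_i-\alpha_{i-1})/3$ and $\bar y_i=y_i+(b_i-b_{i-1})/3$. Replace $b_i$ by $tb_i$ and differentiate in $t$. With sums over $i\bmod n$, we get
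\[\int_0^1g=\frac12\sum b_i\big((y_{i+1}-y_i)+(\bar y_{i+1}-\bar y_i)\big)\ge\frac12\sum b_i\big((y_{i+1}-y_i)-(\bar y_{i+1}-\bar y_i)\big)=\frac32\sum(\bar y_i-y_i)^2 .\]
With $d_i=y_i-i/n$, expansion gives $\mathcal E(\mu)=\frac14+\frac32\sum_{i,j}(d_i-d_j)^2$. The lemma follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}]
Start from a non-torsion closed point in characteristic $0$, and let $Z$ be the sum of its $24$ images under $\mathrm{SL}_2(\mathbb F_3)$. This divisor is symmetric. Put $M=\deg Z$ and $H=H(Z)$. We must bound $H$ from below, so assume that $H\le\min(1,c_0)$. By \eqref{self}, $\|Z\|^2\ll M$.

Choose a valuation ring of $k$ with residue field $\overline{\mathbb F}_p$. Let $F$ be a function on $E$ with divisor $Z-M\cdot O$. It is a polynomial in a Weierstrass coordinate $x$. Scale it so that its coefficients are coprime regular functions on the complement of the cusps, and so that it has a non-zero reduction $\bar F$. The divisor $\bar Z=\operatorname{div}\bar F+M\cdot O$ is effective and $\mathrm{SL}_2(\mathbb F_3)$-invariant.

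For N\'eron's local heights $\lambda_v$ \cite[Chapter VI]{Sil94}, there are constants $c_v$ with
\[v(F(P'))+M\lambda_v(P')=\sum_{P\in Z}\lambda_v(P'-P)+c_v .\]
The product formula gives $\sum c_v=-H$. Define $\bar c_v$ likewise for $\bar F$. At a good place, $c_v=0$ and $\bar c_v\ge0$.

At a cusp, $F$ is a Laurent series $\sum F_lu^l$ with integral coefficients. Its generic valuation on $y_v=y\in(0,1)$ is $\min(v(F_l)+3ly)$. Under reduction this increases by some $g_v(y)\ge0$. Generically $\lambda_v=\frac32\mathbf B_2(y)$, so
\[g_v=\tfrac32\,\mathbf B_2*(\mu_{\bar Z,v}-\mu_{Z,v})+\bar c_v-c_v,\qquad0\le\sum_v\int_0^1g_v\le H-H(\bar Z).\]
Thus $H(\bar Z)\le c_0$, and $\bar Z$ is torsion by Lemma~\ref{13}. For every effective divisor $\Theta$, Lemma~\ref{convex} gives
\begin{equation}\label{close}
\big|\,\|Z+\Theta\|-\|\bar Z+\Theta\|\,\big|^2\le2(M+\deg\Theta)H .
\end{equation}
In particular $\|\bar Z\|^2\ll M$.

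In characteristic $0$, the distribution relation for $\mathbf B_2$ gives $\langle E[n],E[n']\rangle=\gcd(n,n')^2$. So the divisors $O_n$ of points of exact order $n$ are orthogonal, with $\|O_n\|^2=\deg O_n$.

By Igusa's irreducibility theorems \cite[Chapters 10 and 12]{KM85}, the multiplicity of a point in $\bar Z$ depends only on its order. If the order has $p$-part $p^j$, the multiplicity is divisible by $p^j$, because at a cusp the field of the point contains $q^{1/p^j}$. For $p\nmid n$ and $j\ge1$, consider the sums of an $n$-torsion point and a point of order $p^j$, each counted $p^j$ times. They have the same measures as $E[np^j]-pE[np^{j-1}]$ in characteristic $0$. By M\"obius inversion, $\bar Z$ has the same measures as a combination $\sum k_nO_n$ with $k_n\in\Z$.

Put $\Theta=\sum_{k_n>0}k_nO_n$. Orthogonality gives
\[M\le\deg\Theta\le\|\Theta\|^2=\langle\bar Z,\Theta\rangle\le\|\bar Z\|^2\ll M .\]
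On the other hand $Z\cdot\Theta\ge0$, so $\langle Z,\Theta\rangle\le2H\deg\Theta$ by \eqref{shioda}. Applying \eqref{close} to $\Theta$ and to $0$, we find $\langle\bar Z-Z,\Theta\rangle\ll M\sqrt H$. Therefore $M\ll M\sqrt H$, and $H\gg1$.
\end{proof}

This completes the proof of Theorem~\ref{A}.

\end{document}
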